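\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand\Ran{\operatorname{Ran}}
\newcommand\tr{\operatorname{tr}}
\newcommand\E{\mathbb E}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\allowdisplaybreaks

\begin{document}

\title[Twisted conformal Killing fields and the frame flow]
{On Twisted Conformal Killing Tensor Fields\\ and Brin's Holonomy Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The frame flow of a Riemannian manifold transports an orthonormal frame along the geodesic issuing from its first vector. Brin conjectured that, on a closed negatively curved manifold, this flow is ergodic whenever the holonomy group is $SO(n)$. We prove the conjecture for $n\ne7,8,16$ under one conformally invariant assumption, which compares the Weyl tensor with the sectional curvature. The assumption allows arbitrarily bad pinching. It holds for every negatively curved metric conformal to a $\delta$-pinched one with $\delta>2/11$, and thus in the conformal classes of locally symmetric metrics. The proof rests on a sharp twisted version of the vanishing theorem for conformal Killing tensor fields and on a classification of Clifford systems that are invariant under the geodesic flow.
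\end{abstract}

\maketitle

\section{Introduction}

The {\it frame flow} of an oriented Riemannian manifold $(M,g)$ acts on positive orthonormal frames $(e_1,\dots,e_n)$ by parallel transport along the geodesic with initial velocity $e_1$. It preserves the product of the Liouville and Haar measures, and ergodicity will refer to this measure. Throughout the paper, $M$ is smooth, closed and connected, and $n=\dim M\ge4$. A parallel complex or quaternionic structure produces nonconstant first integrals of the frame flow. So, unlike the geodesic flow, the frame flow need not be ergodic in negative curvature.

A trace-free symmetric tensor field $u$ of rank $k$ is {\it conformal Killing} if the polynomial $(\nabla_\xi u)(\xi,\dots,\xi)$ is divisible by $|\xi|^2$. Dairbekov and Sharafutdinov \cite[Theorem 1.6]{DS} proved that such a field vanishes if $k\ge1$ and the sectional curvature is negative. Tensor-valued, or {\it twisted}, solutions of the same equation can exist in negative curvature. As Ceki\'c, Lefeuvre, Moroianu and Semmelmann \cite{CLMS} discovered, they are the obstruction to ergodicity of the frame flow.

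Brin \cite[Conjectures 2.6 and 2.9]{Br} made two conjectures on closed negatively curved manifolds. The first one predicts ergodicity if the curvature is strictly $1/4$-pinched. The second one, the {\it holonomy conjecture}, predicts ergodicity whenever the holonomy group is $SO(n)$. Both hold for odd $n\ne7$ by the theorem of Brin and Gromov \cite{BG}. In the other dimensions, ergodicity was obtained under successively weaker pinching assumptions in \cite{BK,BP,CLMS}, and the first conjecture has recently been proved by H.~Zhang and S.~Zhang \cite{ZZ}. All these theorems concern classes of metrics in which the holonomy cannot be reduced. They do not apply, for example, to any metric on a closed complex hyperbolic manifold, because no such metric is strictly $1/4$-pinched \cite{He,YZ}. We prove the holonomy conjecture in a class where both kinds of behavior occur.

Let $R(v,y)=[\nabla_v,\nabla_y]-\nabla_{[v,y]}$ and $R(v,y,z,w)=\la R(v,y)w,z\ra$, so that the sectional curvature is $K(e_1,e_2)=R(e_1,e_2,e_1,e_2)$. For a negatively curved metric $g$, put
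$$
\Lambda(g)=\max\frac{|R(e_1,e_2,e_3,e_4)|}{|K(e_1,e_2)|},
$$
the maximum being taken over all orthonormal $4$-frames on $M$. The numerator is a component of the Weyl tensor. Let $\Lambda[g]$ be the infimum of $\Lambda(g')$ over all negatively curved metrics $g'$ conformal to $g$.

\begin{Theorem}\label{main}
Let $(M,g)$ be a closed oriented manifold of negative sectional curvature and of dimension $n\ne7,8,16$. If $\Lambda[g]<3$ then exactly one of the following statements is true.

{\rm(a)} The frame flow is ergodic.

{\rm(b)} A finite Riemannian cover of $M$ is K\"ahler, or is quaternion-K\"ahler with $n\ge12$.

In particular, the frame flow is ergodic if the holonomy group is $SO(n)$.
\end{Theorem}

In case (a) the flow is also mixing \cite{Lef}. A metric is {\it pointwise $\delta$-pinched} if $-\kappa(x)\le K\le-\delta\kappa(x)$ at each point $x$ for some positive function $\kappa$.

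\begin{Corollary}\label{cor}
Let $(M,g)$ be closed, oriented and negatively curved, $n\ne7,8,16$. The conclusion of Theorem~$\ref{main}$ holds if $g$ is conformal to a pointwise $\delta$-pinched metric with $\delta>2/11$. In particular, it holds if $g$ is conformal to a $C^2$-small perturbation of a negatively curved locally symmetric metric.
\end{Corollary}

The hypothesis of Theorem~\ref{main} is not a pinching condition. Indeed, if $\Lambda(g)<3$, it is satisfied by $e^{2\lambda\varphi}g$ for every function $\varphi$, all the way up to the first $\lambda>0$ at which some sectional curvature vanishes. The pinching constants of these metrics tend to zero.

We do not prove the holonomy conjecture in full: the case $\Lambda[g]\ge3$ and the three excluded dimensions are left open here.

Theorem~\ref{main} is deduced from two results which require only negativity of the curvature. To state the first one, extend $\la\cdot,\cdot\ra$ bilinearly to complex tangent vectors, and call $\zeta\ne0$ {\it null} if $\la\zeta,\zeta\ra=0$. A {\it field of type $(k,p)$} is a smooth function $f(x,\zeta;b_1,\dots,b_p)$ of a point $x$, a null vector $\zeta$ at $x$, and $p$ complex vectors orthogonal to $\zeta$, with the following properties. It is holomorphic in the vector arguments, homogeneous of degree $k$ in $\zeta$, linear in each $b_j$, and equal to zero if some $b_j=\zeta$. For a real vector $v$, let $\nabla_vf$ be the derivative of $f$ in the direction $v$, the vector arguments being moved by parallel transport. We extend $\nabla_vf$ to complex $v$ by linearity and call $f$ a {\it twisted conformal Killing field} if
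\begin{equation}\label{ck}
(\nabla_\zeta f)(x,\zeta;b_1,\dots,b_p)=0 .
\end{equation}
The restriction of a trace-free conformal Killing field of rank $k$ to null vectors is an example of type $(k,0)$.

\begin{Theorem}\label{degree}
If a closed manifold of negative sectional curvature carries a nonzero twisted conformal Killing field of type $(k,p)$ then $k\le p\,\Lambda[g]$.
\end{Theorem}

For $p=0$, this is the theorem of \cite{DS} quoted above. The estimate is sharp: a complex hyperbolic metric has $\Lambda(g)=1$, and $\la J\zeta,b\ra$ is a solution of type $(1,1)$. The papers \cite{DS,CLMS,ZZ} use integral identities of Pestov type. We use instead a maximum principle, modeled on the vanishing theorem of Kobayashi and Wu \cite{KW}. The idea of treating null vectors as a CR manifold goes back to LeBrun \cite{LeB}.

A {\it Clifford system of rank $r$} on a Euclidean space is a collection of skew-symmetric operators $J_1,\dots,J_r$ satisfying $J_iJ_j+J_jJ_i=-2\delta_{ij}$. Let $\Omega M$ be the unit sphere bundle. A smooth function $u(x,\xi)$ on $\Omega M$ with values in tensors at $x$ is called {\it invariant} if $u(\gamma,\dot\gamma)$ is parallel along every unit speed geodesic $\gamma$.

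\begin{Theorem}\label{clifford}
Let $(M,g)$ be a closed manifold of negative sectional curvature, and let $\pi(x,\xi)$ be an invariant field of orthogonal projectors of rank $r$, $1\le r<n/2$. Assume that, for every $x$, there is a Clifford system on $T_xM$ such that $\Ran\pi(x,\xi)$ is spanned by $J_1\xi,\dots,J_r\xi$ for all $\xi$. Then either $r=1$ and $M$ or its double cover is K\"ahler, or $r=3$ and $M$ is quaternion-K\"ahler.
\end{Theorem}

For $r=1$, this reduces to known facts on nearly K\"ahler manifolds \cite{Gr,Na}, as was noticed in \cite{CLMS}. Parallel Clifford structures are classified in \cite{MS}. In Theorem~\ref{clifford}, the system is not assumed to be parallel. Under strict quarter pinching, such projectors are excluded in \cite{ZZ} by an estimate that cannot survive past $1/4$, where they do occur.

Section 2 collects the results that we borrow. Theorem~\ref{degree} is proved in Section 3. Section 4 is purely algebraic. In Section 5, we derive curvature identities for an invariant Clifford system, and Section 6 deduces Theorem~\ref{clifford} from them. Theorem~\ref{main} and Corollary~\ref{cor} are proved in Section 7.

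\section{Invariant tensor fields on the sphere bundle}

A tensor-valued function $u$ on $\Omega M$ has {\it degree $d$} if the last nonzero term of its fiberwise expansion in spherical harmonics has degree $d$. If, in addition, $u$ is even or odd in $\xi$, it extends to a homogeneous polynomial of degree $d$ in $\xi$ with smooth coefficients. We denote the extension by the same letter. It is not divisible by $|\xi|^2$, and therefore does not vanish identically on null vectors. Invariance of $u$ is equivalent to the polynomial identity
\begin{equation}\label{inv}
(\nabla_\xi u)(\xi)=0,
\end{equation}
which then holds for complex $\xi$ as well.

\begin{Proposition}\label{reduction}
Let $(M,g)$ be closed, oriented and negatively curved, $n\ne7,8$. If the frame flow is not ergodic then $n$ is even, and a finite cover of $M$ carries one of the following invariant fields of finite degree.

{\rm(i)} For $n=4$ or $n\equiv2\pmod4$: an odd unit vector field $W(x,\xi)$ orthogonal to $\xi$.

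{\rm(ii)} For $n\equiv0\pmod4$, $n\ge12$: an even field $\pi(x,\xi)$ of orthogonal projectors of rank $r$, $1\le r<n/2$, such that $\pi(x,\xi)\xi=0$.
\end{Proposition}

This is \cite{BG} together with \cite[Theorem 3.8]{CLMS}, the degree being finite by \cite[Theorem 4.1]{GPSU}; see also \cite[Proposition 2.1]{ZZ}. For $n=134$, one more possibility is left in \cite{CLMS}: a reduction of the structure group of $TS^{133}$ to $G=E_7/\mathbb Z_2$ acting by the adjoint representation. It is ruled out in \cite{ZZ}, and here is a short argument. The orbit map of an orthonormal pair in a Cartan subalgebra, from $G$ to the Stiefel manifold $V_2(\mathbb R^{133})$, factors through the quotient of $G$ by a maximal torus. This quotient has dimension $126$, while $V_2(\mathbb R^{133})$ is $130$-connected. So the orbit map is null-homotopic, and the reduction would give two independent vector fields on $S^{133}$, contrary to \cite{Ad}.

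The next two statements are algebraic. They are needed only when $n\equiv0\pmod4$, $n\ge12$.

\begin{Proposition}[{\cite[Section 3]{ZZ}}]\label{parity}
Let $\pi(\xi)$ be a nonzero even polynomial function on $S^{n-1}$, $n\ge8$, whose values are orthogonal projectors with $\pi(\xi)\xi=0$. Then the degree of $\pi$ is congruent to $2$ modulo $4$.
\end{Proposition}

\begin{Proposition}[Nikolayevsky \cite{Ni}]\label{osserman}
Let $T$ be an algebraic curvature tensor on $\mathbb R^n$, $n\ne8,16$, whose Jacobi operators $T_\xi$ have the same eigenvalues, with multiplicities, for all unit vectors $\xi$. Then there are a Clifford system $J_1,\dots,J_\nu$ and numbers $\lambda_0$ and $\lambda_i\ne\lambda_0$ such that
$$
T_\xi\eta=\lambda_0\eta+\sum_{i=1}^\nu(\lambda_i-\lambda_0)\la J_i\xi,\eta\ra J_i\xi
\quad\mbox{for}\quad |\xi|=1,\ \eta\perp\xi .
$$
\end{Proposition}

\section{Proof of Theorem \ref{degree}}

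We first check that equation \eqref{ck} is conformally invariant.

\begin{Lemma}\label{conformal}
If $f$ is a twisted conformal Killing field of type $(k,p)$ for $g$ then $e^{(2k+p)\varphi}f$ is such a field for $g'=e^{2\varphi}g$.
\end{Lemma}

\begin{proof}
The two connections differ by
$$
\Gamma_vb=d\varphi(v)b+d\varphi(b)v-\la v,b\ra\nabla\varphi .
$$
Hence, for real $v$, the difference $\nabla_vf-\nabla'_vf$ is the derivative of $f$ in its vector arguments in the direction $(\Gamma_v\zeta;\Gamma_vb_1,\dots,\Gamma_vb_p)$. Since $f$ is holomorphic in these arguments, the same is true for complex $v$. Now,
$$
\Gamma_\zeta\zeta=2d\varphi(\zeta)\zeta,\qquad
\Gamma_\zeta b_j=d\varphi(\zeta)b_j+d\varphi(b_j)\zeta .
$$
This gives $\nabla'_\zeta f=\nabla_\zeta f-(2k+p)d\varphi(\zeta)f$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{degree}$]
By Lemma~\ref{conformal}, it is enough to prove $k\le p\Lambda(g)$. We work on the bundle of orthonormal frames. Let $X_a$ be the vector field that transports a frame in parallel in the direction $e_a$. Let $V_{ab}$ be the infinitesimal rotation with $V_{ab}e_a=e_b$ and $V_{ab}e_b=-e_a$. The Ricci identity reads
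\begin{equation}\label{bracket}
[X_1,X_2]=-\sum_{a<b}\rho_{ab}V_{ab},\qquad \rho_{ab}=\la R(e_1,e_2)e_a,e_b\ra .
\end{equation}
Note that $\rho_{12}=|K|$, where $K=K(e_1,e_2)$.

Put $\zeta=e_1+ie_2$ and define a function $F$ with values in $(\mathbb C^{n-2})^{\otimes p}$ by
$$
F_{c_1\dots c_p}=f(x,\zeta;e_{c_1},\dots,e_{c_p}),\qquad 3\le c_j\le n .
$$
Every null vector is a multiple of such a $\zeta$, and $e_3,\dots,e_n$ span $\zeta^\perp$ modulo $\zeta$. So $F\not\equiv0$. We claim that
\begin{equation}\label{cr}
(X_1+iX_2)F=0,\qquad V_{12}F=-ikF,\qquad (V_{1c}+iV_{2c})F=0\quad(c\ge3).
\end{equation}
The first equation is \eqref{ck}. The second one follows from $V_{12}\zeta=-i\zeta$. For the third one, observe that $V_{1c}+iV_{2c}$ annihilates $\zeta$ and sends $e_d$ to $-\delta_{cd}\zeta$ for $d\ge3$. It remains to recall that $f$ is holomorphic and vanishes when some $b_j=\zeta$.

Applying $X_1-iX_2$ to the first equation of \eqref{cr} and using \eqref{bracket}, we get
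\begin{equation}\label{laplace}
(X_1^2+X_2^2)F=i\sum_{a<b}\rho_{ab}V_{ab}F .
\end{equation}
Consider a frame at which $|F|$ attains its maximum, and take the real part of the Hermitian product $(\cdot,\cdot)$ of \eqref{laplace} with $F$. The term with $(a,b)=(1,2)$ contributes $k|K||F|^2$. The terms with $a\le2<b$ contribute nothing, because \eqref{cr} gives
$$
\operatorname{Re}(iV_{1c}F,F)=\tfrac12V_{2c}|F|^2=0,\qquad
\operatorname{Re}(iV_{2c}F,F)=-\tfrac12V_{1c}|F|^2=0 .
$$
The sum of the remaining terms is $i$ times the action of the skew-symmetric matrix $(\rho_{cd})_{c,d\ge3}$ on each of the $p$ indices of $F$. The operator norm of this matrix does not exceed $\Lambda(g)|K|$. Thus, at the maximum,
$$
0\ge\tfrac12(X_1^2+X_2^2)|F|^2\ge\operatorname{Re}\big((X_1^2+X_2^2)F,F\big)\ge\big(k-p\Lambda(g)\big)|K||F|^2 .
$$
Since $K\ne0$, the theorem is proved.
\end{proof}

\begin{Corollary}\label{bounds}
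If $\Lambda[g]<3$ then a field $W$ as in Proposition~$\ref{reduction}$ has degree $1$, and a field $\pi$ as in Proposition~$\ref{reduction}$ has degree at most $4$.
\end{Corollary}

\begin{proof}
Let $W$ have degree $d$. By \eqref{inv}, $\la W(\zeta),b\ra$ is a twisted conformal Killing field of type $(d,1)$. If it is nonzero then $d<3$. Otherwise $W(\zeta)=h(\zeta)\zeta$ on null vectors, where $h$ is a nonzero twisted conformal Killing field of type $(d-1,0)$, so $d\le1$. As $d$ is odd, $d=1$.

Let $\pi$ have degree $d$. The field $f_2=\la\pi(\zeta)b_1,b_2\ra$ is a solution to \eqref{ck} of type $(d,2)$. If $f_2\ne0$ then $d<6$. If $f_2=0$ then
$$
f_1=\la\pi(\zeta)b,v\ra/\la\zeta,v\ra
$$
does not depend on the choice of a vector $v$ with $\la\zeta,v\ra\ne0$, and is a solution of type $(d-1,1)$. If $f_1\ne0$ then $d<4$. Finally, if $f_1=0$ too, then $\pi(\zeta)=h(\zeta)\,\zeta\otimes\zeta$ with a nonzero solution $h$ of type $(d-2,0)$, and $d\le2$. As $d$ is even, $d\le4$ in every case.
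\end{proof}

\section{Algebra of Clifford systems}

In this section, $V$ is an $n$-dimensional Euclidean space with an orthonormal basis $(e_a)$, and $J_1,\dots,J_r$ is a Clifford system on $V$ with $r<n/2$. For $i\ne j$, the operator $J_{ij}=J_iJ_j$ is an orthogonal complex structure. The squared norm of a tensor is the sum of the squares of all its components. By $\E$ we denote the mean over a standard Gaussian vector $\xi\in V$. Recall that
\begin{equation}\label{wick}
\E\,T(\xi,\xi,\xi,\xi)=\sum_{a,b}\big(T_{aabb}+T_{abab}+T_{abba}\big)
\end{equation}
for every $4$-linear form $T$.

\begin{Lemma}\label{division}
Let $P:V\to V$ be a homogeneous polynomial map such that $P(\xi)$ lies in the span of $J_1\xi,\dots,J_r\xi$ for every $\xi$. Then $P(\xi)=\sum h_i(\xi)J_i\xi$ with uniquely determined polynomials $h_i$.
\end{Lemma}

\begin{proof}
We have $|\xi|^2P(\xi)=\sum c_i(\xi)J_i\xi$ with $c_i(\xi)=\la P(\xi),J_i\xi\ra$. We must show that the $c_i$ are divisible by $|\xi|^2$. For a null vector $\zeta$, we get $\sum c_i(\zeta)J_i\zeta=0$.

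Suppose that $J_c=\sum c_iJ_i$ has a nontrivial kernel for some $0\ne c\in\mathbb C^r$. Then $\sum c_i^2=0$ and $J_c^2=0$. The relation $J_cJ_{\bar c}+J_{\bar c}J_c=-2|c|^2$ shows that the kernel coincides with the range, and so has dimension $n/2$. The union of all these kernels has complex dimension at most $n/2+r-2<n-1$. Therefore the $c_i$ vanish on a dense subset of the irreducible cone $\la\zeta,\zeta\ra=0$, which gives the divisibility.
\end{proof}

For a $3$-form $\psi$, define the skew-symmetric operator $\psi(v)$ by $\la\psi(v)y,z\ra=\psi(v,y,z)$.

\begin{Lemma}\label{forms}
Let $3$-forms $\psi_1,\dots,\psi_r$ satisfy
\begin{equation}\label{anti}
\psi_i(v)J_j+J_j\psi_i(v)+\psi_j(v)J_i+J_i\psi_j(v)=0
\end{equation}
for all $i,j$ and $v$. Put $\theta_{ij}=\sum_a\psi_i(e_a)J_je_a$. Then $\theta_{ij}=-\theta_{ji}$, and $w=|\psi_i|^2$ does not depend on $i$. For $i\ne j$,
\begin{gather}
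\E\,|\psi_i(\xi)J_j\xi|^2=w+|\theta_{ij}|^2,\label{f1}\\
\sum_a\tr\big(\psi_i(e_a)\psi_j(J_{ij}e_a)\big)=-w/2,\label{f2}
\end{gather}
and the form $\chi(v,y,z)=\la(\psi_i(v)J_j+J_i\psi_j(v))y,z\ra$ satisfies
\begin{equation}\label{f3}
\chi(J_{ij}v,J_{ij}y,z)=\chi(v,y,z).
\end{equation}
Finally, for every $i$,
\begin{equation}\label{f4}
3\sum_{j\ne i}|\theta_{ij}|^2\le(n+2r-6)\,w .
\end{equation}
\end{Lemma}

\begin{proof}
Applying \eqref{anti} to the vector $v$ and using $\psi_i(v)v=0$, we get $\psi_i(v)J_jv=-\psi_j(v)J_iv$. Hence $\theta_{ij}=-\theta_{ji}$.

Let $A_i$, $B_i$, $C_i$ act on trilinear forms by inserting $J_i$ into the first, second and third argument respectively. Each of the three families is a Clifford system, and operators from different families commute. Equation \eqref{anti} says that $B_j\psi_i+B_i\psi_j=C_j\psi_i+C_i\psi_j$. Since $3$-forms are invariant under cyclic permutations, both sides equal $A_j\psi_i+A_i\psi_j$. In particular,
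\begin{equation}\label{slots}
A_i\psi_i=B_i\psi_i=C_i\psi_i,\qquad (A_j-B_j)\psi_i=-(A_i-B_i)\psi_j .
\end{equation}
Let $i\ne j$. The orthogonal operator $-A_iC_i$ fixes $\psi_i$ and anticommutes with $A_jB_j$. Therefore
\begin{equation}\label{orth}
\la A_j\psi_i,B_j\psi_i\ra=0 .
\end{equation}
Taking norms in the second equation of \eqref{slots}, we obtain $|\psi_i|=|\psi_j|$.

For a fixed $c$, the quadratic form $\psi_i(\xi,J_j\xi,e_c)$ has the matrix $N=(B_j\psi_i)(\cdot,\cdot,e_c)$, whose transpose is $-(A_j\psi_i)(\cdot,\cdot,e_c)$. By \eqref{wick}, its mean square is $(\tr N)^2+|N|^2+\la N,N^{t}\ra$. Summation over $c$ and \eqref{orth} give \eqref{f1}.

Multiply the second equation of \eqref{slots} by $A_i\psi_j$. The right-hand side gives $-w$. On the left-hand side,
$$
\la A_j\psi_i,A_i\psi_j\ra=-\la\psi_i,A_jA_i\psi_j\ra,\qquad
\la B_j\psi_i,A_i\psi_j\ra=-\la\psi_i,A_iA_j\psi_j\ra=\la\psi_i,A_jA_i\psi_j\ra .
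$$
Thus $\la\psi_i,A_jA_i\psi_j\ra=w/2$. This is \eqref{f2}, because $A_jA_i$ inserts $J_{ij}$ into the first argument.

Next, $\chi=B_j\psi_i-C_i\psi_j$. For $L=A_iA_j+B_iB_j$, equations \eqref{slots} give
\begin{align*}
LB_j\psi_i&=-A_jB_jA_i\psi_i-B_i\psi_i=-(1+A_jB_j)C_i\psi_i,\\
LC_i\psi_j&=-C_iA_j(A_i-B_i)\psi_j=C_iA_j(A_j-B_j)\psi_i=-(1+A_jB_j)C_i\psi_i .
\end{align*}
Hence $L\chi=0$. Applying $B_iB_j$, we get $A_iA_jB_iB_j\chi=\chi$, which is \eqref{f3}.

To prove \eqref{f4}, fix $i$, write $\theta_j=\theta_{ij}$, and let $j,l$ run over the indices different from $i$. Put $S=\sum|\theta_j|^2$ and
$$
\Theta(v,y,z)=\sum_j\big(\la J_jv,y\ra\la\theta_j,z\ra+\la J_jy,z\ra\la\theta_j,v\ra+\la J_jz,v\ra\la\theta_j,y\ra\big).
$$
Then $\la\psi_i,\Theta\ra=3S$, and the Clifford relations give
$$
|\Theta|^2=3nS-6\sum_{j,l}\la J_j\theta_l,J_l\theta_j\ra
=3nS-12S+6\Big|\sum_jJ_j\theta_j\Big|^2\le3(n+2r-6)S .
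$$
Now \eqref{f4} follows from the Cauchy--Schwarz inequality.
\end{proof}

We will need the following remark. Suppose that $V$ is an orthogonal sum of subspaces invariant under all $J_i$. The operators $A_i,B_i,C_i$ preserve the resulting block decomposition of trilinear forms. So \eqref{slots}, \eqref{orth} and the equality of norms hold in each block, and \eqref{f1} has an evident version with $\xi$ confined to one summand.

Let $R$ be an algebraic curvature tensor on $V$ with scalar curvature $s$. For an orthogonal complex structure $I$, put
$$
s(I)=\sum_{a,b}R(e_a,e_b,Ie_a,Ie_b).
$$

\begin{Lemma}\label{means}
For anticommuting orthogonal complex structures $I$ and $J$,
\begin{gather}
\sum_{a,b}R(e_a,Ie_a,e_b,Ie_b)=2s(I),\label{m1}\\
\E\,R(\xi,I\xi,\xi,I\xi)=s+3s(I),\label{m2}\\
\E\,R(\xi,J\xi,I\xi,IJ\xi)=-2s(J)+s(I)+s(IJ).\label{m3}
\end{gather}
\end{Lemma}

\begin{proof}
By the Bianchi identity, the summand in \eqref{m1} equals
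$$
R(e_a,e_b,Ie_a,Ie_b)-R(Ie_a,e_b,e_a,Ie_b).
$$
Passing to the basis $(Ie_a)$ in the second term, we obtain \eqref{m1}. The same change of basis shows that the three sums in \eqref{wick} are $2s(I)$, $s$, $s(I)$ for \eqref{m2}, and $-2s(J)$, $s(I)$, $s(IJ)$ for \eqref{m3}.
\end{proof}

\section{Curvature identities for an invariant Clifford system}

The hypotheses of Theorem~\ref{clifford} are in force in this section and in the next one.

Let $\mathcal E_x$ consist of all operators $L$ on $T_xM$ such that $L\xi\in\Ran\pi(x,\xi)$ for every unit $\xi$. By Lemma~\ref{division}, $\mathcal E_x$ is spanned by the Clifford system given at $x$. Thus $\mathcal E$ is the kernel of a smooth bundle map and has constant dimension $r$, so it is a smooth vector bundle. We equip it with the metric $-\frac1n\tr(LL')$. Every local orthonormal frame $J_1,\dots,J_r$ of $\mathcal E$ is a Clifford system.

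Invariance of $\pi$ implies that $(\nabla_\xi J_i)\xi\in\Ran\pi(x,\xi)$. By Lemma~\ref{division},
$$
(\nabla_\xi J_i)\xi=\sum_j\omega_{ij}(\xi)J_j\xi
$$
for uniquely determined $1$-forms $\omega_{ij}$. They are skew-symmetric in $i,j$, since $\la J_i\dot\gamma,J_j\dot\gamma\ra$ is constant along a geodesic. So they define a metric connection on $\mathcal E$. Let $D$ be the covariant derivative that uses this connection on the indices $i,j,\dots$ and the Levi-Civita connection on tensors. Put
$$
\psi_i(v)=D_vJ_i=\nabla_vJ_i-\sum_j\omega_{ij}(v)J_j .
$$
These operators are skew-symmetric and $\psi_i(\xi)\xi=0$, so the $\psi_i$ are $3$-forms. Differentiation of the Clifford relations gives \eqref{anti}. The Ricci identity takes the form
\begin{equation}\label{ricci}
D^2_{v,y}J_i-D^2_{y,v}J_i=[R(v,y),J_i]+\sum_lF_{il}(v,y)J_l,
\end{equation}
where the $2$-forms $F_{il}=-F_{li}$ represent the curvature of $\mathcal E$.

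The next lemma is a twisted version of Gray's identity for nearly K\"ahler manifolds \cite{Gr}.

\begin{Lemma}\label{gauss}
For every $i$ and all tangent vectors $\xi,\eta$,
\begin{equation}\label{G}
|\psi_i(\xi)\eta|^2=R(\xi,\eta,\xi,\eta)-R(\xi,\eta,J_i\xi,J_i\eta)+\sum_lF_{il}(\xi,\eta)\la J_l\xi,J_i\eta\ra .
\end{equation}
\end{Lemma}

\begin{proof}
Since $\psi_i$ is a $3$-form, $(D^2_{\xi,\xi}J_i)\eta=-(D^2_{\xi,\eta}J_i)\xi$ and $(D^2_{\eta,\xi}J_i)\xi=0$. Differentiating $|J_i\eta|^2=|\eta|^2$ twice in the direction $\xi$, we obtain
$$
|\psi_i(\xi)\eta|^2=-\la(D^2_{\xi,\xi}J_i)\eta,J_i\eta\ra=\la(D^2_{\xi,\eta}J_i-D^2_{\eta,\xi}J_i)\xi,J_i\eta\ra .
$$
It remains to substitute \eqref{ricci}.
\end{proof}

From now on, let $r\ge2$. For $i\ne j$, put $\phi_{ij}=-\sum_aF_{ij}(e_a,J_{ij}e_a)$. Denote by $t$, $\sigma$, $\tau$, $\phi$ the arithmetic means of
$$
|\theta_{ij}|^2,\qquad s(J_i),\qquad s(J_{ij}),\qquad \phi_{ij}
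$$
over the ordered pairs $i\ne j$. Like $w$ and $s$, they do not depend on the frame of $\mathcal E$, and are functions on $M$. Integrals below are taken over $M$ with respect to the Riemannian volume.

\begin{Lemma}\label{scalars}
The following equalities hold:
\begin{align}
w&=s-\sigma+(r-1)\phi,\label{E1}\\
w+t&=s-2\sigma+5\tau+(n+2)\phi,\label{E2}\\
w+t&=s+4\sigma-\tau+2(r-2)\phi\qquad\mbox{if}\ r\ne3,\label{E3}\\
\int(4\tau+n\phi)&=\int(2t-w).\label{E4}
\end{align}
\end{Lemma}

\begin{proof}
Put $\xi=e_a$ and $\eta=e_b$ in \eqref{G}, and sum over $a,b$. This gives $w=s-s(J_i)+\sum_{l\ne i}\phi_{il}$, and hence \eqref{E1}.

Put $\eta=J_{ij}\xi$ in \eqref{G} and take the Gaussian mean. Since $\psi_i(\xi)$ anticommutes with $J_i$, the left-hand side is given by \eqref{f1}. The last sum in \eqref{G} reduces to $-F_{ij}(\xi,J_{ij}\xi)|\xi|^2$, whose mean is $(n+2)\phi_{ij}$. With the help of \eqref{m2} and \eqref{m3}, we get
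$$
w+|\theta_{ij}|^2=s+5s(J_{ij})-s(J_i)-s(J_j)+(n+2)\phi_{ij},
$$
and hence \eqref{E2}.

Now put $\eta=J_j\xi$, $j\ne i$. Only the indices $l\ne i,j$ contribute to the last sum in \eqref{G}. For such $l$, we have $\la J_l\xi,J_iJ_j\xi\ra=\la N\xi,\xi\ra$ with the symmetric operator $N=-J_lJ_iJ_j$. If $r\ge4$, this operator anticommutes with a fourth member of the system, so $\tr N=0$. By \eqref{wick},
$$
\E\big[F_{il}(\xi,J_j\xi)\la N\xi,\xi\ra\big]=2\sum_aF_{il}(Ne_a,J_je_a)=2\phi_{il}.
$$
If $r=2$, there are no such $l$. In both cases,
$$
w+|\theta_{ij}|^2=s+5s(J_j)-s(J_i)-s(J_{ij})+2\sum_{l\ne i,j}\phi_{il},
$$
which gives \eqref{E3}.

To prove \eqref{E4}, observe that $\tr(\psi_i(y)J_j)=-\la\theta_{ij},y\ra$. Differentiate this equality and antisymmetrize. By \eqref{ricci}, for $i\ne j$,
\begin{multline*}
\la D_y\theta_{ij},v\ra-\la D_v\theta_{ij},y\ra=2\tr\big(R(v,y)J_{ij}\big)-nF_{ij}(v,y)\\
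+\tr\big(\psi_i(y)\psi_j(v)\big)-\tr\big(\psi_i(v)\psi_j(y)\big).
\end{multline*}
Put $v=e_a$ and $y=J_{ij}e_a$, and sum over $a$. In view of \eqref{m1} and \eqref{f2}, we obtain
$$
2\sum_a\la J_{ij}D_{e_a}\theta_{ij},e_a\ra=4s(J_{ij})+n\phi_{ij}+w .
$$
On the other hand, $\sum_a(D_{e_a}J_{ij})e_a=\theta_{ij}$. So the globally defined vector field $Y=\sum_{i\ne j}J_{ij}\theta_{ij}$ satisfies
$$
\operatorname{div}Y=\sum_{i\ne j}\Big(\sum_a\la J_{ij}D_{e_a}\theta_{ij},e_a\ra-|\theta_{ij}|^2\Big).
$$
The last two formulas and $\int\operatorname{div}Y=0$ give \eqref{E4}.
\end{proof}

\section{Proof of Theorem \ref{clifford}}

We distinguish three cases.

\subsection*{The case $r=1$}
After passing to a double cover if necessary, $\mathcal E$ is spanned by a global almost complex structure $J$ with $(\nabla_\xi J)\xi=0$. That is, $M$ is nearly K\"ahler. A complete simply connected nearly K\"ahler manifold is the Riemannian product of a K\"ahler manifold and a strict nearly K\"ahler manifold, and the latter has positive Ricci curvature \cite{Gr,Na}. Since our curvature is negative, the strict factor of the universal cover is trivial. Thus $\nabla J=0$.

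\subsection*{The case $r\ne1,3$}
We show that this case cannot occur. Put $m=n+4r-12$. This number is positive because $n>2r$. Subtracting \eqref{E1} from \eqref{E2} and from \eqref{E3}, we get
$$
-\sigma+5\tau+(n-r+3)\phi=t,\qquad 5\sigma-\tau+(r-3)\phi=t .
$$
Hence
$$
24\sigma+m\phi=6t,\qquad 24\tau+(6n-m)\phi=6t .
$$
Together with \eqref{E4}, the second of these equalities gives $m\int\phi=6\int(t-w)$. Then the first one gives $4\int\sigma=\int w$. By \eqref{E1},
$$
\int(s+3\sigma)=\int\big(w+4\sigma-(r-1)\phi\big)=\int\Big(2w-\frac{6(r-1)}m(t-w)\Big).
$$
Inequality \eqref{f4} implies $3(r-1)t\le(n+2r-6)w$. Therefore
$$
\int(s+3\sigma)\ge\frac{10r-18}{m}\int w\ge0 .
$$
But $s+3\sigma$ is everywhere negative, since by \eqref{m2} it is a mean of sectional curvatures with a positive weight. This is a contradiction.

\subsection*{The case $r=3$}
We may orient $\mathcal E$ by passing to a double cover. Then $\varepsilon=J_1J_2J_3$ is a globally defined symmetric involution commuting with all $J_i$. Let $V_\pm$ be its eigenbundles and let $n_\pm$ be their ranks. We have $J_1J_2=-\varepsilon J_3$, and likewise for cyclic permutations of the indices.

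We claim that all $\psi_i$ vanish on $V_+\times V_+\times V_+$ and on $V_-\times V_-\times V_-$. Differentiate the equality $J_1J_2=-\varepsilon J_3$. The operator $\nabla_v\varepsilon$ interchanges $V_+$ and $V_-$. So, on $V_\pm^3$, the form $\chi$ of Lemma~\ref{forms} with $(i,j)=(1,2)$ equals $\mp\psi_3$. Now \eqref{f3} gives $\psi_3(J_3v,J_3y,z)=\psi_3(v,y,z)$ there, while \eqref{slots} gives the same equality with the opposite sign. Hence $\psi_3=0$ on $V_\pm^3$, and the same is true for $\psi_1$ and $\psi_2$.

If one of $V_\pm$ is zero, then $J_1,J_2,J_3$ span a quaternionic structure and all $\psi_i$ vanish. Thus $\mathcal E$ is a parallel subbundle, and $M$ is quaternion-K\"ahler. It remains to exclude the possibility that $n_+,n_->0$.

Choose the basis $(e_a)$ adapted to the splitting. Define $s_\pm$, $\sigma_\pm$, $\phi_\pm$ and $\theta^\pm_{ij}$ by the same sums as $s$, $\sigma$, $\phi$ and $\theta_{ij}$, but over the basis vectors of $V_\pm$ only. Let $t_\pm$ be the mean of $|\theta^\pm_{ij}|^2$. Define $s_0$ and $\sigma_0$ by the same sums as $s$ and $\sigma$, but over $e_a\in V_+$ and $e_b\in V_-$. Let $u_\pm$ be the squared norm of the restriction of $\psi_i$ to $V_\pm\times V_\pm\times V_\mp$. It does not depend on $i$, by the remark after Lemma~\ref{forms}. Put $u=u_++u_-$. By the claim, $\theta^\pm_{ij}\in V_\mp$, and we have
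\begin{equation}\label{split}
w=3u,\qquad t=t_++t_-,\qquad \phi=\phi_++\phi_-,\qquad \tau=\sigma_++\sigma_--2\sigma_0 .
\end{equation}

Repeat the proofs of \eqref{E1} and \eqref{E2} with $\xi$ and $\eta$ confined to $V_\pm$. On this subspace, the operators $J_{ij}$ coincide with the $J_l$ up to sign. We obtain
\begin{equation}\label{blocks}
u_\pm=s_\pm-\sigma_\pm+2\phi_\pm,\qquad
u_\pm+t_\pm=s_\pm+3\sigma_\pm+(n_\pm+2)\phi_\pm .
\end{equation}
As before, $s_\pm+3\sigma_\pm<0$. So the second equality implies
\begin{equation}\label{positive}
\phi_+>0,\qquad\phi_->0 .
\end{equation}
The difference of equalities \eqref{blocks} is $4\sigma_\pm+n_\pm\phi_\pm=t_\pm$. Summing \eqref{G} over $\xi=e_a\in V_+$ and $\eta=e_b\in V_-$, we get $u=s_0-\sigma_0$. Substitution of these relations and of \eqref{split} into \eqref{E4} yields
\begin{equation}\label{key}
\int(n_-\phi_++n_+\phi_-)=\int(t+8s_0-11u).
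\end{equation}

To estimate $t$, we use Walczak's formula \cite{Wa} for two complementary orthogonal distributions on a closed manifold:
\begin{equation}\label{walczak}
\int s_0=\int\sum_\pm\big(|\tr h_\pm|^2-|h_\pm|^2+|T_\pm|^2\big).
\end{equation}
Here $h_\pm$ and $T_\pm$ are the symmetric and skew-symmetric parts of the second fundamental form of $V_\pm$. Let $\xi\in V_\pm$. Since $\psi_3(\xi)\xi=0$ and $\psi_1(\xi)J_2J_3\xi=\mp\psi_1(\xi)J_1\xi=0$, we have
$$
\pm2h_\pm(\xi,\xi)=(\nabla_\xi\varepsilon)\xi=J_1\psi_2(\xi)J_3\xi .
$$
The indices can be permuted cyclically. Taking the trace gives $4|\tr h_\pm|^2=t_\pm$. Taking the Gaussian mean square over $V_\pm$ and using \eqref{f1} gives
$$
4\big(|\tr h_\pm|^2+2|h_\pm|^2\big)=u_\pm+t_\pm .
$$
So $8|h_\pm|^2=u_\pm$, and \eqref{walczak} implies $\int t\le\int(4s_0+u/2)$.

The right-hand side of \eqref{key} is therefore at most $\int(12s_0-21u/2)$. This is negative, because $s_0$ is a sum of sectional curvatures. The left-hand side is positive by \eqref{positive}. The contradiction completes the proof of Theorem~\ref{clifford}. \qed

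\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem~$\ref{main}$]
If (b) holds then the closure $G$ of the holonomy group is a proper subgroup of $SO(n)$. The holonomy reduction defines a continuous map of the frame bundle onto $G\backslash SO(n)$ which is constant along the orbits of the frame flow. So (a) fails.

Conversely, assume that the frame flow is not ergodic, and pass to the finite cover given by Proposition~\ref{reduction}. The inequality $\Lambda[g]<3$ remains valid on the cover.

In case (i), Corollary~\ref{bounds} shows that $W(x,\xi)=J(x)\xi$ for a field of operators $J$. Since $W$ is a unit vector orthogonal to $\xi$, the operator $J$ is orthogonal and skew-symmetric. Theorem~\ref{clifford}, applied to $\pi=W\otimes W$, gives (b).

In case (ii), the degree of $\pi$ is at most $4$ by Corollary~\ref{bounds}. By Proposition~\ref{parity}, it equals $2$ on every fiber. Fix $x$ and write $\la\pi(\xi)y,z\ra=Q(\xi,\xi,y,z)$, where the $4$-linear form $Q$ is symmetric in the first pair and in the second pair of arguments. The identity $\pi(\xi)\xi=0$ means that the symmetrization of $Q$ in the first three arguments vanishes. As is well known, in this situation
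$$
T(v,y,z,z')=\tfrac23\big(Q(v,z,y,z')-Q(v,z',y,z)\big)
$$
is an algebraic curvature tensor with the Jacobi operators $T_\xi=\pi(\xi)$. On $\xi^\perp$, they have the eigenvalue $1$ with multiplicity $r$ and the eigenvalue $0$ with multiplicity $n-1-r$.

Apply Proposition~\ref{osserman}. Since $n\ge12$ and $n\ne16$, the Radon--Hurwitz bound on the rank of a Clifford system gives $\nu<n/2$. So the eigenvalue $\lambda_0$ has multiplicity at least $n/2>r$. Hence $\lambda_0=0$, $\nu=r$, and $\Ran\pi(\xi)$ is spanned by $J_1\xi,\dots,J_r\xi$. Theorem~\ref{clifford} now gives (b).
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor}$]
For a pointwise $\delta$-pinched metric $g'$, Berger's inequality \cite{Be} states that $|R(e_1,e_2,e_3,e_4)|\le\frac23(1-\delta)\kappa$ on orthonormal $4$-frames. Hence
$$
\Lambda(g')\le\frac{2(1-\delta)}{3\delta},
$$
and the right-hand side is less than $3$ exactly when $\delta>2/11$. Negatively curved locally symmetric metrics are $1/4$-pinched, and $1/4>2/11$.
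\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} J.~F.~Adams, Vector fields on spheres, {\it Ann. of Math.} {\bf75} (1962), 603--632.

\bibitem{Be} M.~Berger, Sur quelques vari\'et\'es riemanniennes suffisamment pinc\'ees, {\it Bull. Soc. Math. France} {\bf88} (1960), 57--71.

\bibitem{Br} M.~Brin, Ergodic theory of frame flows, in: {\it Ergodic Theory and Dynamical Systems II}, Progr. Math. {\bf21}, Birkh\"auser, 1982, 163--183.

\bibitem{BG} M.~Brin and M.~Gromov, On the ergodicity of frame flows, {\it Invent. Math.} {\bf60} (1980), 1--7.

\bibitem{BK} M.~Brin and H.~Karcher, Frame flows on manifolds with pinched negative curvature, {\it Compositio Math.} {\bf52} (1984), 275--297.

\bibitem{BP} K.~Burns and M.~Pollicott, Stable ergodicity and frame flows, {\it Geom. Dedicata} {\bf98} (2003), 189--210.

\bibitem{CLMS} M.~Ceki\'c, T.~Lefeuvre, A.~Moroianu, and U.~Semmelmann, On the ergodicity of the frame flow on even-dimensional manifolds, {\it Invent. Math.} {\bf238} (2024); arXiv:2111.14811.

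\bibitem{DS} N.~S.~Dairbekov and V.~A.~Sharafutdinov, On conformal Killing symmetric tensor fields on Riemannian manifolds, {\it Siberian Adv. Math.} {\bf21} (2011), 1--41.

\bibitem{Gr} A.~Gray, The structure of nearly K\"ahler manifolds, {\it Math. Ann.} {\bf223} (1976), 233--248.

\bibitem{GPSU} C.~Guillarmou, G.~P.~Paternain, M.~Salo, and G.~Uhlmann, The X-ray transform for connections in negative curvature, {\it Comm. Math. Phys.} {\bf343} (2016), 83--127.

\bibitem{He} L.~Hern\'andez, K\"ahler manifolds and $1/4$-pinching, {\it Duke Math. J.} {\bf62} (1991), 601--611.

\bibitem{KW} S.~Kobayashi and H.~Wu, On holomorphic sections of certain hermitian vector bundles, {\it Math. Ann.} {\bf189} (1970), 1--4.

\bibitem{LeB} C.~LeBrun, Twistor CR manifolds and three-dimensional conformal geometry, {\it Trans. Amer. Math. Soc.} {\bf284} (1984), 601--616.

\bibitem{Lef} T.~Lefeuvre, Isometric extensions of Anosov flows via microlocal analysis, {\it Comm. Math. Phys.} {\bf399} (2023), 453--479.

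\bibitem{MS} A.~Moroianu and U.~Semmelmann, Clifford structures on Riemannian manifolds, {\it Adv. Math.} {\bf228} (2011), 940--967.

\bibitem{Na} P.-A.~Nagy, On nearly-K\"ahler geometry, {\it Ann. Global Anal. Geom.} {\bf22} (2002), 167--178.

\bibitem{Ni} Y.~Nikolayevsky, Osserman conjecture in dimension $n\ne8,16$, {\it Math. Ann.} {\bf331} (2005), 505--522.

\bibitem{Wa} P.~G.~Walczak, An integral formula for a Riemannian manifold with two orthogonal complementary distributions, {\it Colloq. Math.} {\bf58} (1990), 243--252.

\bibitem{YZ} S.-T.~Yau and F.~Zheng, Negatively $\frac14$-pinched Riemannian metric on a compact K\"ahler manifold, {\it Invent. Math.} {\bf103} (1991), 527--535.

\bibitem{ZZ} H.~Zhang and S.~Zhang, Pinching and tensorial rigidity for ergodicity of frame flows, preprint, 2026, arXiv:2608.09600.

\end{thebibliography}

\end{document}
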